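\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\len}{length}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
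\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Lifting Enriques surfaces with all their automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oguiso and Yu found the smallest positive entropy of an automorphism of a complex Enriques surface and asked whether new entropies occur in characteristic $p\geq 3$. We prove that they do not. In fact, every Enriques surface over an algebraically closed field of odd characteristic lifts to the Witt vectors together with its full automorphism group and all of its smooth rational curves. The K3 cover may be supersingular and the automorphisms may be wild. As a consequence, the smallest dynamical degree greater than one is the Salem number $\tau_8\approx 1.58234$ in every odd characteristic, which answers a question of Brandhorst and Zach. The proof splits the Hodge filtration by means of the Borcherds $\Phi$-function and then uses Frobenius to lift the Hodge line.
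\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>2$, let $W$ be its ring of Witt vectors, and put $K=W[1/p]$. By an Enriques surface we mean a smooth projective surface $Y$ with numerically trivial canonical class and $b_2(Y)=10$. The \emph{dynamical degree} $\lambda(g)$ of an automorphism $g$ of $Y$ is the spectral radius of $g^*$ on the numerical lattice $\Num(Y)$. Its logarithm is the \emph{entropy} of $g$.

Oguiso and Yu \cite{OY} proved that the smallest dynamical degree greater than one on complex Enriques surfaces is the largest real root $\tau_8\approx 1.58234$ of
\[x^6-x^4-2x^3-x^2+1.\]
They asked whether some dynamical degree is realised only in positive characteristic, and they singled out the case $p\geq 3$ \cite[Question 1.4]{OY}. In characteristic two the answer is yes: Martin, Mezzedimi and Veniani \cite{MMV} constructed an automorphism whose dynamical degree is Lehmer's number $\lambda_{10}\approx 1.17628$. In odd characteristic they excluded this one value. Brandhorst and Zach \cite{BZ} realised $\tau_8$ in every odd characteristic and asked whether it is the minimum.

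We settle the case of odd characteristic by proving a lifting theorem. Write $\cR(Y)$ for the set of smooth rational curves on $Y$.

\begin{theorem}\label{thm:main}
Let $Y$ be an Enriques surface over $k$. There is a smooth projective $W$-scheme $\cY$ with special fibre $Y$ which has the following properties.
\begin{enumerate}
\item Every smooth rational curve on $Y$ lifts to $\cY$.
\item The specialisation map $\Num(\cY_{\overline K})\to\Num(Y)$ is an isometry. It identifies the nef cones, and it identifies $\cR(\cY_{\overline K})$ with $\cR(Y)$.
\item Both restriction maps
\[\Aut(Y)\longleftarrow \Aut(\cY/W)\longrightarrow \Aut(\cY_{\overline K})\]
are isomorphisms.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:complex}
For every Enriques surface $Y$ over $k$ there are a complex Enriques surface $Y'$, an isomorphism $\Aut(Y)\cong\Aut(Y')$, and an equivariant isometry $\Num(Y)\cong\Num(Y')$ which identifies the nef cones and the classes of smooth rational curves.
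\end{corollary}

The two questions above now have the following answers.

\begin{theorem}\label{thm:entropy}
Every dynamical degree of an automorphism of an Enriques surface over $k$ is the dynamical degree of an automorphism of a complex Enriques surface. The smallest one greater than one is $\tau_8$.
\end{theorem}

Several special cases of Theorem~\ref{thm:main} were known. If the K3 cover is ordinary, one can use the canonical lift, see Laface and Tirabassi \cite{LT} and Srivastava \cite{Sri}. Jang \cite{Jang} lifts a single automorphism of a K3 surface under a tameness assumption, and Wang \cite{Wang} applies such lifts to Enriques surfaces whose cover has finite height. Martin showed that general unnodal Enriques surfaces have the same automorphism group as over $\CC$ \cite{Martin2}, and his classification of the surfaces with finite automorphism group \cite{Martin1} contains no new types in odd characteristic. Theorem~\ref{thm:main} needs no assumption on the K3 cover, on the rational curves or on the group. In particular it covers wild actions in characteristics $3$ and $5$, and the lift is unramified.

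\begin{remark}
Theorem~\ref{thm:main} fails for $p=2$ by \cite{MMV}. Its analogue for K3 surfaces fails already for a single automorphism, by Esnault and Oguiso \cite{EO}. The converse of Corollary~\ref{cor:complex} is false as well, since some of the complex types with finite automorphism group do not exist in characteristics $3$ and $5$ \cite{Martin1}.
\end{remark}

The proof treats automorphisms and rational curves at the same time. We use the group $G$ generated by the automorphisms and by one reflection for each smooth rational curve. This is the crystalline counterpart of the modular stabiliser of Brandhorst and Gonz\'alez-Alonso \cite{BG}. It acts on the anti-invariant part $H$ of the crystalline cohomology of the K3 cover, and we have to lift the Hodge line from $H/pH$ to a $G$-stable isotropic line in $H$. As $G$ may act with elements of order $p$, we cannot average over it.

Two observations replace averaging. First, the square of the Borcherds $\Phi$-function has weight $8$, which is prime to $p$. Its logarithmic derivative therefore splits the Hodge filtration over the whole deformation space, in a way compatible with $G$ (Theorem~\ref{thm:splitting}). This is modelled on the splitting for elliptic curves given by the Eisenstein series $E_2$ \cite[Appendix 1]{Katz}. Second, Frobenius turns such a splitting modulo $p^n$ into a $G$-stable line modulo $p^{n+1}$ (Lemma~\ref{lem:step}). This step is a count of lengths in the manner of Miyata \cite{Miyata}. For $n=1$ it resembles the relation between lifts and splittings found by Deligne and Illusie \cite{DI}.

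\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects the facts we need on deformations and crystalline cohomology. In Section~\ref{sec:borcherds} we construct the splitting of the Hodge filtration. Section~\ref{sec:line} contains the linear algebra which lifts the Hodge line. Theorem~\ref{thm:main} is proved in Section~\ref{sec:lift}, and Section~\ref{sec:appl} gives the applications.

\section{Preliminaries and notation}\label{sec:prelim}

We put $W_n=W/p^nW$ and $W_\infty=W$, and write $\sigma$ for the Frobenius of $W$. Bilinear forms are written $x.y$. A \emph{line} in a free module is a direct summand of rank one. If a group $G$ acts on a $W$-module $V$ and $\chi\colon G\to W^\times$ is a character, then $V^\chi$ is the submodule on which $G$ acts by $\chi$.

\subsection{Enriques surfaces}\label{sec:enriques}
Let $Y$ be an Enriques surface over $k$, let $X$ be its K3 cover, and let $\epsilon$ be the covering involution. We write $\Aut(X,\epsilon)$ for the centraliser of $\epsilon$, so that $\Aut(Y)=\Aut(X,\epsilon)/\langle\epsilon\rangle$. Neither $X$ nor $Y$ has non-zero global vector fields.

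In any characteristic other than two, $\Num(Y)$ is unimodular of signature $(1,9)$. A class in the positive cone is ample if and only if it is positive on every $C\in\cR(Y)$, and the curves in $\cR(Y)$ correspond bijectively to the facets of the nef cone. See \cite[Section 2.2]{CDL} or \cite[Section 3]{BG}. The preimage of $C\in\cR(Y)$ in $X$ is a disjoint union of two smooth rational curves $\tilde C$ and $\epsilon(\tilde C)$.

\subsection{Deformations}\label{sec:def}
The deformation space of $X$ is formally smooth of relative dimension $20$ over $W$ \cite{Del}. Since $p$ is odd, the fixed locus of $\epsilon$ in it is formally smooth too. We denote this locus by $\Spf R$, where
\[R\cong W[[t_1,\dots,t_{10}]].\]
Over $R$ the involution $\epsilon$ lifts and acts freely. As $H^2(Y,\cO_Y)=0$, an ample line bundle extends to the quotient. We thus get smooth projective families $\cX_R\to\cY_R\to\Spec R$. The group $\Aut(X,\epsilon)$ acts compatibly on $R$ and on $\cX_R$.

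Let $\cH$ be the $(-1)$-eigenspace of $\epsilon$ on $H^2_{\mathrm{dR}}(\cX_R/R)$. It is free of rank $12$ with a unimodular symmetric bilinear form. It carries the Gauss--Manin connection $\nabla$ and the Hodge filtration $F^2\subseteq F^1\subseteq\cH$. Here $F^2$ is the isotropic line of relative $2$-forms and $F^1=(F^2)^\perp$. Write $\nabla_i$ for the derivative along $\partial/\partial t_i$. The Kodaira--Spencer map is an isomorphism \cite[Section 2]{Del}, which means that for any generator $\omega$ of $F^2$
\begin{equation}\label{eq:KS}
\omega,\ \nabla_1\omega,\ \dots,\ \nabla_{10}\omega\quad\text{is a basis of }F^1.
\end{equation}

Let $H$ be the $(-1)$-eigenspace of $\epsilon$ on $H^2_{\mathrm{cris}}(X/W)$. Then $H/pH$ is the fibre of $\cH$ at the closed point. We call the fibre $\ell_0\subseteq H/pH$ of $F^2$ the \emph{Hodge line}. For $C\in\cR(Y)$ put
\[\delta_C=c_1(\tilde C)-\epsilon^*c_1(\tilde C)\in H.\]
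We have $\delta_C^2=-4$, and the reduction of $\delta_C$ is orthogonal to $\ell_0$.

\begin{lemma}\label{lem:RC}
The line bundle $\cO_X(\tilde C)$ extends precisely over a quotient $R_C$ of $R$ which is a power series ring over $W$ in nine variables.
\end{lemma}
\begin{proof}
The locus is defined by one equation \cite[Proposition 1.5]{Del}. Modulo $p$, the linear part of this equation is given on the tangent space $\Hom(\ell_0,\ell_0^\perp/\ell_0)$ by pairing with $\delta_C/2$. It is not zero, because $\delta_C^2\not\equiv0\pmod p$ and so the reduction of $\delta_C$ does not lie in $\ell_0$.
\end{proof}

If $\cL$ is the extension of $\cO_X(\tilde C)$ over $R_C$, we set
\[\hat\delta_C=c_1(\cL)-\epsilon^*c_1(\cL)\in\cH\otimes_RR_C.\]

\subsection{Crystalline cohomology}
Let $1\leq n\leq\infty$. A \emph{$W_n$-point} is a local $W$-algebra homomorphism $x\colon R\to W_n$. For such a point, crystalline cohomology gives a functorial isometry $x^*\cH\cong H\otimes W_n$. Let $\ell_x\subseteq H\otimes W_n$ be the image of $x^*F^2$. The following is the crystalline local Torelli theorem.

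\begin{proposition}\label{prop:torelli}
The map $x\mapsto\ell_x$ is an $\Aut(X,\epsilon)$-equivariant bijection from the set of $W_n$-points to the set of isotropic lines in $H\otimes W_n$ which reduce to $\ell_0$. The point $x$ factors through $R_C$ if and only if $\delta_C.\ell_x=0$, and then $x^*\hat\delta_C$ is the image of $\delta_C$.
\end{proposition}
\begin{proof}
See \cite[Section 2]{Jang}; we recall why the statement holds for finite $n$. The lifts of a point from $W_n$ to $W_{n+1}$ form a torsor under the tangent space of $R/pR$. The isotropic lifts of its line form a torsor under $\Hom(\ell_0,\ell_0^\perp/\ell_0)$. Since $p$ is odd, the higher divided powers vanish on $p^nW_{n+1}$. Hence $x\mapsto\ell_x$ is compatible with the two torsor structures via the Kodaira--Spencer isomorphism, and bijectivity follows by induction. At each step a line bundle extends if and only if its crystalline Chern class lies in $F^1$ \cite[Proposition 1.12]{Ogus}. As $\ell_x$ is anti-invariant, $c_1(\tilde C).\ell_x=0$ is equivalent to $\delta_C.\ell_x=0$.
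\end{proof}

Let $\phi$ be the crystalline Frobenius divided by $p$. It is a $\sigma$-linear bijection of $H[1/p]$ with $\phi(x).\phi(y)=\sigma(x.y)$. It commutes with $\Aut(X,\epsilon)$ and fixes every $\delta_C$.

\begin{lemma}\label{lem:mazur}
Let $v,v'\in H$ be isotropic vectors with $v.v'=1$ such that the reduction of $v$ spans $\ell_0$. Put $M=\langle v,v'\rangle^\perp\subseteq H$. Then
\[\phi^{-1}(H)=W\,p^{-1}v\oplus M\oplus W\,pv'.\]
\end{lemma}
\begin{proof}
The lattice $H'=\phi^{-1}(H)$ is unimodular and contains $pH$. By Mazur's theorem \cite[Theorem 8.26]{BO}, the image of $L=H\cap H'$ in $H/pH$ is $\ell_0^\perp$. Hence $L=Wv\oplus M\oplus Wpv'$. The discriminant form of $L$ is a hyperbolic plane over $k$, with isotropic lines spanned by $v'$ and by $p^{-1}v$. So $L$ has exactly two unimodular overlattices. The first is $H$, and $H'\neq H$ must be the second.
\end{proof}

\section{Splitting the Hodge filtration}\label{sec:borcherds}

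In this section we carry the Borcherds $\Phi$-function from $\CC$ to $\QQ$ and then to the ring $R$. Pappas \cite{Pappas} showed by an algebraic argument that the Hodge bundle of Enriques surfaces is torsion. We need the more precise information that a power prime to $p$ is trivial.

\subsection{The Borcherds $\Phi$-function}
Let $N=U\oplus U(2)\oplus E_8(2)$, of signature $(2,10)$. Let $\cD$ be one of the two components of the cone
\[\{z\in N\otimes\CC\mid z^2=0,\ z.\bar z>0\},\]
and let $O^+(N)$ be its stabiliser in $O(N)$. The tangent space of $\cD$ at $z$ is $z^\perp$.

Let $Y'$ be a complex Enriques surface and $\omega$ a non-zero holomorphic $2$-form on its cover $X'$. There is an isometry from the anti-invariant part of $H^2(X',\ZZ)$ to $N$ which maps $\omega$ into $\cD$, and it is unique up to $O^+(N)$. The image of $\omega$ is not orthogonal to any $(-2)$-vector of $N$. For an $O^+(N)$-invariant function $\Psi$ on $\cD$ we write $\Psi(Y',\omega)$ for its value at this image.

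Let $f=(f_1,f_2,f_3)$ be quadratic forms in $x_1,x_2,x_3$ and $f'=(f_1',f_2',f_3')$ quadratic forms in $x_4,x_5,x_6$. Suppose that the equations $f_i+f_i'=0$ define a smooth surface $X_{f,f'}\subseteq\PP^5$ on which the sign change of $x_4,x_5,x_6$ acts freely. The quotient $Y_{f,f'}$ is an Enriques surface. We write $\omega_{f,f'}$ for the residue $2$-form on $X_{f,f'}$. By theorems of Verra and Cossec, every complex Enriques surface without smooth rational curves is of this form, see \cite[Section 1]{KMY}.

\begin{theorem}[Borcherds; Kawaguchi, Mukai and Yoshikawa]\label{thm:phi}
There is a holomorphic function $\Psi$ on $\cD$ with the following properties.
\begin{enumerate}
\item It is invariant under $O^+(N)$, and $\Psi(tz)=t^{-8}\Psi(z)$ for $t\in\CC^\times$.
\item It vanishes exactly on the hyperplanes orthogonal to the $(-2)$-vectors of $N$.
\item $\Psi(Y_{f,f'},\omega_{f,f'})=\Res(f)\Res(f')$, where $\Res$ is the resultant.
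\end{enumerate}
\end{theorem}
\begin{proof}
Take $\Psi=(\pi^2/2)^8\Phi^2$, where $\Phi$ is the form of weight $4$ constructed in \cite{Bor}, normalised as in \cite{KMY}. Its square has trivial character by \cite[Lemma 2.1]{KMY}. Part (3) is \cite[Theorem 1.2]{KMY} combined with homogeneity.
\end{proof}

We denote by $M(Y',\omega)\subseteq\omega^\perp$ the kernel of the differential $d\Psi$ at $\omega$. By homogeneity it does not change when $\omega$ is rescaled. Since $d\Psi(\omega)=-8\Psi(Y',\omega)\neq0$, it is a complement to $\CC\omega$ in $\omega^\perp$.

\begin{lemma}\label{lem:complexroot}
Let $L$ be a line bundle on $X'$ such that $\delta=c_1(L)-\epsilon^*c_1(L)$ has square $-4$. Then $\delta\in M(Y',\omega)$.
\end{lemma}
\begin{proof}
For $y\in N$ we have $y.\delta=2\,y.c_1(L)\in2\ZZ$. Hence the reflection $s$ in $\delta$ lies in $O^+(N)$. It fixes $\omega$, because $\delta$ is algebraic. As $\Psi$ is invariant under $s$, we get $d\Psi(\delta)=d\Psi(s\delta)=-d\Psi(\delta)$ at $\omega$.
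\end{proof}

\subsection{Families over $\QQ$}
Let $T$ be a smooth integral scheme of finite type over $\QQ$. Let $\cX_T\to\cY_T\to T$ be a smooth projective family of Enriques surfaces with their K3 covers, and let $\omega_T$ be a nowhere vanishing relative $2$-form on $\cX_T$. We write $\cH_T$ for the anti-invariant part of the relative second de Rham cohomology.

\begin{proposition}\label{prop:rational}
Suppose that the Kodaira--Spencer map of $\cY_T$ is surjective at every point.
\begin{enumerate}
\item There is a unit $\psi\in\cO(T)^\times$ with $\psi(t)=\Psi(\cY_t,\omega_t)$ for all $t\in T(\CC)$.
\item As $\xi$ runs over the local vector fields on $T$, the sections
\[\nabla_\xi\omega_T+\frac{\xi(\psi)}{8\psi}\,\omega_T\]
span a subbundle $\cM_T\subseteq\cH_T$ of rank $10$. Its fibre at $t\in T(\CC)$ is $M(\cY_t,\omega_t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The period map is open, so the geometric generic fibre of $\cY_T$ has no smooth rational curves. It is therefore of the form $Y_{f,f'}$. By spreading out we find an \'etale morphism $T'\to T$, with $T'$ non-empty and of finite type, over which the family is $X_{f,f'}\to Y_{f,f'}$ for quadratic forms with coefficients in $\cO(T')$. There we have $\omega_T=c\,\omega_{f,f'}$ with $c\in\cO(T')^\times$.

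By Theorem~\ref{thm:phi}, the regular function $c^{-8}\Res(f)\Res(f')$ takes the value $\Psi(\cY_t,\omega_t)$ at every complex point over $t$. Its two pullbacks to the reduced scheme $T'\times_TT'$ thus agree, and it descends to a regular function $\psi$ on a dense open subset of $T$. The function $t\mapsto\Psi(\cY_t,\omega_t)$ is holomorphic and nowhere zero on all of $T(\CC)$. Hence $\psi$ has neither zeros nor poles.

(2) Near a complex point choose a flat marking and a holomorphic eighth root of $\psi$. Then $z=\psi^{1/8}\omega_T$ satisfies $\Psi(z)=1$, so the derivatives of $z$ lie in $M(\cY_t,\omega_t)$. Up to the factor $\psi^{1/8}$, these derivatives are the sections in the statement. They span $\omega_t^\perp/\CC\omega_t$ by the assumption on the Kodaira--Spencer map, so they span $M(\cY_t,\omega_t)$. The span has constant rank $10$ and $T$ is reduced, so it is a subbundle.
\end{proof}

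We will use the following transformation rule. Let $B$ be a $\QQ$-algebra which is a domain, and let $a_1,a_2\colon\Spec B\to T$ be morphisms. Suppose there is an isomorphism between the two pulled back families of double covers under which $a_1^*\omega_T=c\,a_2^*\omega_T$, with $c\in B^\times$. Then
\begin{equation}\label{eq:rule}
a_1^*\psi=c^{-8}\,a_2^*\psi.
\end{equation}
Indeed, all the data are defined over a finitely generated subalgebra of $B$. There the identity can be checked at complex points, where it follows from Theorem~\ref{thm:phi}(1).

\subsection{The splitting over $R$}

\begin{theorem}\label{thm:splitting}
There are isotropic vectors $\omega,\omega'\in\cH$ with $F^2=R\omega$ and $\omega.\omega'=1$, and a character $\chi\colon\Aut(X,\epsilon)\to\mu_8(W)$, such that the following hold.
\begin{enumerate}
\item $g^*\omega=\chi(g)\,\omega$ and $g^*\omega'=\chi(g)^{-1}\omega'$ for all $g\in\Aut(X,\epsilon)$.
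\item $\hat\delta_C.\omega=\hat\delta_C.\omega'=0$ in $R_C$ for all $C\in\cR(Y)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose an embedding $\cY_R\subseteq\PP^r_R$. Consider the open subscheme of the Hilbert scheme of $\PP^r_\QQ$ which parametrises smooth Enriques surfaces. For such a surface $Y'$ the groups $H^1(\cO_{Y'}(1))$, $H^2(\cO_{Y'})$ and $H^2(T_{Y'})$ vanish. The Euler sequence and the normal bundle sequence then show that this subscheme is smooth and that its Kodaira--Spencer map is surjective.

Take the component to which $\Spec R[1/p]$ maps. Let $T$ be the $\mathbb G_m$-torsor over it which parametrises trivialisations of the bicanonical bundle. Taking the square root of the trivialisation gives a family $\cX_T\to\cY_T$ with a $2$-form $\omega_T$, to which Proposition~\ref{prop:rational} applies. Every generator $\omega$ of $F^2$ defines a morphism
\[a\colon\Spec R[1/p]\to T\]
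which pulls $(\cX_T,\omega_T)$ back to $(\cX_R,\omega)$.

\emph{The form $\omega$.} The element $a^*\psi$ is a unit of $R[1/p]$. As $p$ is a prime element of $R$, we have $a^*\psi=p^mu$ with $m\in\ZZ$ and $u\in R^\times$. The ring $R$ is strictly henselian and $p$ is odd, so $u$ has an eighth root in $R$. We replace $\omega$ by $u^{1/8}\omega$ and change $a$ accordingly. By \eqref{eq:rule} we now have
\[a^*\psi=p^m.\]
Let $g\in\Aut(X,\epsilon)$ and write $g^*\omega=c\,\omega$ with $c\in R^\times$. Applying \eqref{eq:rule} to $a\circ g$ and $a$ gives $p^m=c^{-8}p^m$. Hence $c\in\mu_8(R)=\mu_8(W)$, and we put $\chi(g)=c$.

\emph{The vector $\omega'$.} Let $\cM$ be the span of $\nabla_1\omega,\dots,\nabla_{10}\omega$. It does not depend on the coordinates $t_i$. Since $\chi(g)$ is a constant, $\cM$ is stable under $\Aut(X,\epsilon)$. By \eqref{eq:KS} it maps isometrically onto $F^1/F^2$ and is therefore unimodular. So $\cM^\perp$ is a unimodular plane containing the isotropic line $R\omega$. It contains a unique isotropic vector $\omega'$ with $\omega.\omega'=1$. Uniqueness gives $g^*\omega'=\chi(g)^{-1}\omega'$, which proves (1).

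\emph{The curves.} The Gauss--Manin connection commutes with base change, and $a^*\psi$ is constant. Hence the chain rule gives $\nabla_i\omega\in a^*\cM_T$ for all $i$. Both $\cM[1/p]$ and $a^*\cM_T$ are direct summands of rank $10$, so they are equal.

We have to show that $\hat\delta_C\in\cM\otimes_RR_C$. By Lemma~\ref{lem:RC}, $R_C$ is a domain of characteristic zero, so we may invert $p$. The morphism $\Spec R_C[1/p]\to T$ and the line bundle extending $\cO_X(\tilde C)$ are defined over a finitely generated $\QQ$-subalgebra of $R_C[1/p]$. It suffices to check the claim at the complex points of this subalgebra. There it follows from Proposition~\ref{prop:rational}(2) and Lemma~\ref{lem:complexroot}.
\end{proof}

\section{Lifting the Hodge line}\label{sec:line}

This section is linear algebra and uses only Lemma~\ref{lem:mazur}. Let $G\subseteq O(H)$ be any subgroup which commutes with $\phi$. Let $\chi\colon G\to W^\times$ be a character of finite order prime to $p$. The group $G$ need not be finite.

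\begin{definition}
Let $1\leq n<\infty$. A line $\ell\subseteq H/p^nH$ is \emph{admissible} if it is isotropic, is $G$-stable and reduces to $\ell_0$. An admissible line is \emph{split} if there are isotropic vectors
\[v\in(H/p^nH)^\chi\quad\text{and}\quad v'\in(H/p^nH)^{\chi^{-1}}\]
with $\ell=W_nv$ and $v.v'=1$.
\end{definition}

\begin{lemma}\label{lem:step}
If $H/p^nH$ contains a split admissible line, then $H/p^{n+1}H$ contains an admissible line.
\end{lemma}
\begin{proof}
By Hensel's lemma we can lift $v$ and $v'$ to isotropic vectors of $H$ with $v.v'=1$. We keep their names and put
\[M=\langle v,v'\rangle^\perp,\qquad e=p^{-1}v,\qquad e'=pv'.\]
By Lemma~\ref{lem:mazur}, the lattice $H'=\phi^{-1}(H)$ equals $We\oplus M\oplus We'$. It contains $pH$, and it is $G$-stable because $G$ commutes with $\phi$. We compare the $G$-modules
\[V=H/p^nH\quad\text{and}\quad V'=H'/p^nH'.\]

By assumption $V=W_nv\oplus\overline M\oplus W_nv'$ is a direct sum of $G$-modules, where $\overline M=M/p^nM$. For $g\in G$ we have
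\[ge'-\chi(g)^{-1}e'\in p^{n+1}H\subseteq p^nH'.\]
Thus $G$ acts on $W_ne'\subseteq V'$ by $\chi^{-1}$, and it preserves the orthogonal complement $E=\overline M\oplus W_ne'$ of $e'$ in $V'$. For $m\in M$ we can write, with $m_1\in M$ and $\alpha,\beta\in W$,
\[gm=m_1+p^n(\alpha v+\beta v')=m_1+p^{n+1}\alpha e+p^{n-1}\beta e'.\]
This shows that $E/W_ne'$ is isomorphic, as a $G$-module, to the summand $\overline M$ of $V$.

Let $G_0=\ker\chi$. Taking $G_0$-invariants is left exact, so
\[\len E^{G_0}\leq n+\len\overline M^{G_0}.\]
On the other hand, $\phi$ induces a $\sigma$-linear $G$-equivariant bijection $V'\to V$. Therefore
\[\len\,(V')^{G_0}=\len V^{G_0}=2n+\len\overline M^{G_0}.\]
The map $(V')^{G_0}\to W_n$ given by $y\mapsto y.e'$ has kernel $E^{G_0}$. By the last two formulas its image has length at least $n$, so it is surjective.

Choose $y\in(V')^{G_0}$ with $y.e'=1$. The group $G/G_0$ is cyclic of order prime to $p$, so $(V')^{G_0}$ is a direct sum of eigenspaces. Only the $\chi$-eigenspace pairs non-trivially with $e'$. Hence we may assume that $y\in(V')^\chi$. Then $\chi(g)^2y^2=y^2$ for all $g\in G$, which shows that $y^2e'$ lies in $(V')^\chi$ as well. Lift $y$ to $H'$ and replace it by
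\[y-\frac{y^2}{2\,y.e'}\,e'.\]
Now $y\in H'$ is isotropic, $y.e'$ is a unit, and $gy-\chi(g)y\in p^nH'$ for all $g\in G$.

Put $v_1=py$. It is an isotropic vector of $H$, and $v_1\equiv(y.e')\,v\pmod{pH}$. For all $g\in G$ we have
\[gv_1-\chi(g)v_1\ \in\ p^{n+1}H'\ \subseteq\ Wp^nv+p^{n+1}H\ =\ Wp^nv_1+p^{n+1}H.\]
So $v_1$ spans an admissible line in $H/p^{n+1}H$.
\end{proof}

The new line need not reduce to the old one modulo $p^n$. The next proof does not require this.

\begin{proposition}\label{prop:line}
Suppose that $\ell_0$ is $G$-stable and that, for every $n$, every admissible line in $H/p^nH$ is split. Then there are vectors $v\in H^\chi$ and $v'\in H^{\chi^{-1}}$ such that $v$ is isotropic, the reduction of $v$ spans $\ell_0$, and $v.v'$ is a unit.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:step} and induction there is a split admissible line modulo $p^n$ for every $n$.

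The endomorphisms $g-\chi(g)$ of $H$ span a finitely generated $W$-module. So there is a linear map $\theta\colon H\to H^s$, for some $s$, such that $H^\chi=\ker\theta$ and $(H/p^nH)^\chi=\ker(\theta\bmod p^n)$ for all $n$. Let $n$ be larger than the valuations of all non-zero elementary divisors of $\theta$. Then every element of $(H/p^nH)^\chi$ is congruent modulo $p$ to an element of $H^\chi$. The same holds for $\chi^{-1}$ if $n$ is large.

From a split admissible line modulo $p^n$ we thus obtain $v\in H^\chi$ and $v'\in H^{\chi^{-1}}$ such that the reduction of $v$ spans $\ell_0$ and $v.v'\equiv1\pmod p$. If $\chi^2\neq1$, then $v$ is isotropic. If $\chi^2=1$, then $v'\in H^\chi$. Since $v^2\equiv0\pmod p$, Hensel's lemma gives $t\in pW$ with $(v+tv')^2=0$, and we replace $v$ by $v+tv'$.
\end{proof}

\section{Lifting automorphisms and rational curves}\label{sec:lift}

We now apply Section~\ref{sec:line} to a specific group. For $C\in\cR(Y)$ let
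\[s_C(y)=y+\tfrac12(y.\delta_C)\,\delta_C\]
be the reflection of $H$ in $\delta_C$. Let $G\subseteq O(H)$ be generated by all the $s_C$ and by the image of $\Aut(X,\epsilon)$. It commutes with $\phi$, because $\phi(\delta_C)=\delta_C$.

The reflections act trivially on $\ell_0$, and $\Aut(X,\epsilon)$ acts on it by the reduction of the character $\chi$ of Theorem~\ref{thm:splitting}. So $\ell_0$ is $G$-stable and $G$ acts on it through $\mu_8(k)$. We denote the Teichm\"uller lift of this character again by $\chi\colon G\to\mu_8(W)$. It satisfies $\chi(s_C)=1$.

\begin{lemma}\label{lem:stable}
Let $1\leq n\leq\infty$ and let $x$ be a $W_n$-point such that $\ell_x$ is $G$-stable. Then $x$ is fixed by $\Aut(X,\epsilon)$ and factors through $R_C$ for every $C\in\cR(Y)$. If $n$ is finite, then $\ell_x$ is split.
\end{lemma}
\begin{proof}
The point $x$ is fixed by Proposition~\ref{prop:torelli}. Let $v=x^*\omega$ and $v'=x^*\omega'$, with $\omega$ and $\omega'$ as in Theorem~\ref{thm:splitting}. By part (1) of that theorem, $\Aut(X,\epsilon)$ acts on $v$ and $v'$ by $\chi$ and $\chi^{-1}$.

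Let $C\in\cR(Y)$. As $s_C$ preserves $\ell_x=W_nv$, we have $(v.\delta_C)\,\delta_C\in W_nv$. The vectors $v$ and $\delta_C$ are linearly independent modulo $p$, since $v^2=0$ and $\delta_C^2=-4$. Hence $v.\delta_C=0$. By Proposition~\ref{prop:torelli}, $x$ factors through $R_C$ and $x^*\hat\delta_C$ is the image of $\delta_C$. Theorem~\ref{thm:splitting}(2) now gives $v'.\delta_C=0$. So $s_C$ fixes $v$ and $v'$, and all generators of $G$ act on these two vectors as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every admissible line is of the form $\ell_x$ by Proposition~\ref{prop:torelli}, so it is split by Lemma~\ref{lem:stable}. Proposition~\ref{prop:line} gives a $G$-stable isotropic line in $H$ which reduces to $\ell_0$. Let $x\colon R\to W$ be the corresponding point, and let $\cX\to\cY\to\Spec W$ be the pullback of $\cX_R\to\cY_R$ along $x$. By Lemma~\ref{lem:stable}, $x$ is fixed by $\Aut(X,\epsilon)$ and factors through every $R_C$.

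(1) Let $C\in\cR(Y)$. The line bundle $\cO_X(\tilde C)$ extends to $\cX$. Since $H^1(X,\cO_X(\tilde C))=0$, its section extends too. The zero scheme of this section is smooth over $W$ and disjoint from its image under $\epsilon$, because this is so in the special fibre. Its image in $\cY$ is a lift of $C$.

(2) Specialisation preserves the intersection form, and both lattices are unimodular of rank $10$. Hence it is an isometry. A class which is ample on $Y$ is ample on $\cY_{\overline K}$, as ampleness is an open condition. Conversely, a class which is ample on $\cY_{\overline K}$ lies in the positive cone and, by (1), is positive on every $C\in\cR(Y)$. So it is ample on $Y$. The nef cones therefore agree. So do their facets, and hence the classes of smooth rational curves (Section~\ref{sec:enriques}).

(3) Since $x$ is fixed by $\Aut(X,\epsilon)$, every automorphism of $Y$ extends to $\cY$. As $H^0(Y,T_Y)=0$, the extension is unique, and it remains unique after base change to a finite extension of $W$. Thus the left map is an isomorphism. The right map is injective because $\cY$ is flat and separated over $W$.

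Let $h\in\Aut(\cY_{\overline K})$. It is defined over a finite extension of $K$, with ring of integers $W'$. Choose an ample line bundle $\cL$ on $\cY$. By (2), the extension of $h^*\cL$ to $\cY_{W'}$ is ample on the special fibre. As $Y$ is not ruled, the theorem of Matsusaka and Mumford \cite[Theorem 2]{MM} shows that $h$ extends to an automorphism of $\cY_{W'}$. Its reduction is an automorphism of $Y$, which extends to $\cY$. By uniqueness this extension induces $h$. So the right map is surjective.
\end{proof}

\begin{remark}
Suppose that $k$ is the algebraic closure of a perfect field $k_0$ and that $Y$ is defined over $k_0$. Then $\cY$ can be chosen to be defined over $W(k_0)$. Indeed, choose a K3 cover over $k_0$. The Galois group acts semilinearly on $H$, normalises $G$ and preserves $\ell_0$. It therefore preserves the direct summands $H^\chi$ and $H^{\chi^{-1}}$, which descend to $W(k_0)$. By Proposition~\ref{prop:line}, $\ell_0$ lies in the reduction of $H^\chi$ and is not orthogonal to the reduction of $H^{\chi^{-1}}$. So the last paragraph of the proof of that proposition can be carried out over $W(k_0)$. Finally, Proposition~\ref{prop:torelli} holds over any perfect field of odd characteristic.
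\end{remark}

\section{Applications to entropy and finite order automorphisms}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
Let $\cY$ be as in Theorem~\ref{thm:main}. The surface $\cY_{\overline K}$ is defined over the algebraic closure of a finitely generated field. Embed this field in $\CC$ and let $Y'$ be the resulting complex surface. The automorphism scheme of an Enriques surface in characteristic zero is \'etale, and its smooth rational curves are rigid. Hence the automorphism group, the numerical lattice and the set of smooth rational curves do not change under extensions of algebraically closed fields. The specialisation map is equivariant because the automorphisms extend to $\cY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
The dynamical degree depends only on the action on the numerical lattice, so the first statement follows from Corollary~\ref{cor:complex}. By \cite[Theorem 1.1]{OY}, every dynamical degree greater than one is then at least $\tau_8$. The value $\tau_8$ is attained in every odd characteristic by \cite[Corollary 1.3]{BZ}.
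\end{proof}

Together with \cite{OY} and \cite{MMV}, this determines the smallest positive entropy of Enriques surfaces in all characteristics. It is $\log\lambda_{10}$ in characteristic two and $\log\tau_8$ otherwise.

Corollary~\ref{cor:complex} also transfers other restrictions on automorphisms from $\CC$ to $k$. We record two examples.

\begin{corollary}
Let $Y$ be an Enriques surface over $k$ and let $g\in\Aut(Y)$.
\begin{enumerate}
\item If $g$ has finite order, then this order is $1,2,3,4,5,6$ or $8$. More generally, every finite group which acts faithfully on $Y$ acts faithfully on a complex Enriques surface, even if its order is divisible by $p$.
\item Modulo $2$, the characteristic polynomial of $g^*$ on $\Num(Y)$ is a product of reductions of $m$-th cyclotomic polynomials with $m\in\{1,3,5,7,9\}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Over $\CC$ the list of orders is due to Mukai and Ohashi \cite{MO,Ohashi}, and (2) is due to Brandhorst, Rams and Shimada \cite[Theorem 1.1]{BRS}. Now apply Corollary~\ref{cor:complex}.
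\end{proof}

\end{document}
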